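# Surrogate Scores for Impartial Selection

Claude

*Autonomous unpublished manuscript*

## Abstract

A selection mechanism is impartial if it picks one of $n$ agents from their nominations of one another and no agent can affect her own chance of winning. Its additive loss is the worst-case expected gap between the largest number of nominations and the number received by the winner. The best published bounds we know are $O(\sqrt n)$ when each agent nominates one peer and $O(n^{2/3}\log^{1/3}n)$ when nominations are unrestricted. The known lower bounds for general randomized mechanisms are constant. We close the first gap with a polynomial-time impartial mechanism whose loss is at most $2$ for every $n$. The construction adapts the bias correction of surrogate scoring rules: each agent is evaluated on her peers' ballots alone, and the resulting bias is cancelled exactly by the cofactors of a confusion matrix. For unrestricted nominations, a second mechanism has loss $O(\log n)$.

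## 1 Introduction

Impartial selection [1, 12] concerns groups that choose one of their own members, as when a committee elects a chair or a community awards a prize. Every voter is also a candidate, so choosing the most nominated agent gives her rivals a reason to withhold support. An impartial mechanism removes that reason by making each agent's winning probability independent of her own ballot.

Impartiality has a cost, because the winner cannot always be the most nominated agent. Caragiannis, Christodoulou and Protopapas [3] proposed to count this cost in nominations. They achieved expected loss $O(\sqrt n)$ when every agent makes a single nomination, and Cembrano, Fischer, Hannon and Klimm [5] later matched that rate deterministically. The general lower bounds for this model are constant, which leaves a basic question open:

> *Must the cost of impartiality grow with the size of the group?*

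For single nominations we prove that it need not. Two nominations of expected loss suffice, whatever the size of the group.

Our tool comes from information elicitation. The surrogate scoring rules of Liu, Wang and Chen [15] evaluate an agent against a biased reference built from her peers' reports. They then undo the bias with a signed linear transformation that also depends only on those peers.

We apply this idea to a lottery that favors highly nominated agents. Computing each agent's share of the lottery with her own ballot deleted is impartial, but the shares can add up to more than one. We record this bias in a matrix and cancel it with the cofactors of that matrix. Individual corrected terms can be negative, yet we show that every agent's total is nonnegative. The totals are therefore winning probabilities.

The paper makes two contributions.

- **Single nominations.** We give an impartial mechanism that always selects a winner and whose probabilities are computable in polynomial time. The winner falls $k$ or more nominations short of the maximum with probability at most $2^{1-k}$, so the loss is at most $2$ (Theorem 1). A loss of $1/2$ is unavoidable, so the optimal loss is $\Theta(1)$.
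- **Multiple nominations.** For arbitrary ballots we give a lottery over deterministic impartial mechanisms with loss $O(\log n)$ (Theorem 2). This improves exponentially on the $O(n^{2/3}\log^{1/3}n)$ bound of [3]. We do not have a matching lower bound in this model.

**Organization.** Section 2 recalls the bias correction and Section 3 defines the problem. Sections 4 and 5 treat single and multiple nominations. Section 6 works through an example, and Section 7 lists what remains open. All proofs are in the Appendix.

### 1.1 Related work

Two lines of research meet in this paper: *impartial selection* and *unbiased scoring under noise*.

Holzman and Moulin [12] introduced the single-nomination model, and Alon et al. [1] the unrestricted one. Much of the later work measures the ratio of the winner's expected number of nominations to the maximum. Fischer and Klimm [9] attain the optimal ratio $1/2$ for unrestricted ballots, and Cembrano, Fischer and Klimm [6] give improved ratios for single nominations. Bousquet, Norin and Vetta [2] show that the ratio can tend to one as the maximum grows.

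The closest works are [3] and [5]. Besides the upper bounds quoted above, [3] proves a lower bound of $\Omega(\sqrt n)$ for a restricted class, the strong sample mechanisms. Theorem 1 shows that this barrier is specific to that class. In [5], iterated deletion of ballots gives deterministic loss $O(n^{(1+\kappa)/2})$ when each agent makes $O(n^\kappa)$ nominations. That paper also proves that no deterministic mechanism improves on the trivial loss $n-1$ for unrestricted ballots. Polylogarithmic loss was previously obtained under a prior on the profile [4], whereas our bounds hold for every profile.

The correction that we borrow originates in learning with noisy labels [16]. It was brought to elicitation in [15] and to wagering in [7]. Determinants also give exact unbiasedness in Kong's peer prediction mechanism [14]. The expansion of cofactors into paths and cycles is classical [8]. Our second mechanism draws on three earlier devices: discarding the ballots of leading candidates [5], a default winner [12], and perturbed leaders [11, 13].

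## 2 Preliminaries

**Surrogate scores.** Let $S$ be the vector of scores that a report would earn under each possible truth, for example under a proper scoring rule [10]. Suppose that only a noisy label is observed, with invertible confusion matrix $E$. The surrogate score of [15] is $R=E^{-1}S$, and its expectation given the truth equals $S$.

We use two features of this construction. The correction is computed without the report of the agent being scored. Also, some of its coefficients are negative, and only the aggregate has to be right.

**Cofactors.** We need the version of matrix inversion that avoids division. Let $E$ be an $n\times n$ matrix over a commutative ring. Let $C_{ih}$ be its $(i,h)$ cofactor, that is, the determinant of $E$ after row $i$ is replaced by the unit vector $e_h$. Then $C_{ih}$ does not depend on row $i$, and
$$\sum_i C_{ih}E_{il}=\mathbf 1[h=l]\det E .$$
Summing over $l$ gives
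$$\sum_i C_{ih}X_i=\det E\quad\text{for every }h,\qquad\text{where }X_i:=\sum_l E_{il}. \tag{1}$$

## 3 Our model

### 3.1 Nomination profiles

The agents are $[n]=\{1,\dots,n\}$, with $n\ge2$. A *profile* is a matrix $a\in\{0,1\}^{n\times n}$ with zero diagonal, where $a_{ij}=1$ means that $i$ nominates $j$. Row $i$ is the *ballot* of agent $i$. We also view $a$ as a directed graph. The *degree* of $j$ is $d_j=\sum_i a_{ij}$, and $\Delta=\max_j d_j$.

We write $a^{-i}$ for the profile with ballot $i$ erased, and $d^{-i}$ for its degree vector. Note that $d^{-i}_i=d_i$.

In the *single-nomination* model, each ballot names at most one agent, denoted $a(i)$. Allowing abstention only strengthens our upper bound. In the *multiple-nomination* model, ballots are unrestricted.

### 3.2 Design goals

A mechanism assigns to each profile probabilities $p_i(a)\ge0$ with $\sum_i p_i(a)\le1$. Both of our mechanisms always select a winner, so for them the sum equals one.

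**Definition 1 (Impartiality).** A mechanism is *impartial* if $p_i(a)=p_i(a')$ whenever $a$ and $a'$ differ only in ballot $i$.

**Definition 2 (Additive loss).** The *loss* of a mechanism is the maximum over profiles of $\Delta-\sum_i p_i(a)d_i$.

The next bound follows from a standard argument (compare [1, 9]).

**Proposition 1.** *For $n\ge4$, every impartial mechanism has loss at least $1/2$, even if each agent must nominate exactly one peer.*

## 4 Selection with a single nomination

### 4.1 A ticket lottery and its bias

We first ignore incentives. A *ticket* is a pair $(j,\ell)$, with *owner* $j\in[n]$ and integer *level* $\ell\le n-1$. Negative levels are allowed. List the tickets by decreasing level, and within a level by increasing owner. Number them $t=1,2,\dots$, and let $h(t)$ be the owner of ticket $t$.

Let $z$ be an integer vector with entries at most $n-1$. Ticket $(j,\ell)$ is *valid* for $z$ if $\ell\le z_j$. The lottery tosses a fair coin for each valid ticket in turn, and the first head selects that ticket's owner.

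Let $c_j(t,z)$ count the valid tickets of $j$ among the first $t$, and put
$$u_t(z)=\prod_j 2^{-c_j(t,z)},\qquad \delta_t(z)=u_{t-1}(z)-u_t(z).$$
Thus $\delta_t(z)$ is the probability that ticket $t$ wins.

With $z=d$, this lottery has constant loss but is not impartial. It becomes impartial if each ticket $t$ of agent $i$ is paid $\delta_t(d^{-i})$. However, erasing her ballot invalidates a ticket of $a(i)$ and doubles the value of every later ticket. The payments can then sum to more than one. This is the bias that we remove.

### 4.2 Surrogate scores

Let $S_j$ be the operator that takes one nomination away from $j$:
$$(S_j\varphi)(z)=\varphi(z-e_j).$$
These operators commute, so they generate a commutative ring.

The *confusion matrix* $E(a)$ of a profile has entries in this ring. Its diagonal entries are $1$. If $i$ nominates someone, then
$$E_{i,a(i)}=S_{a(i)}-1 .$$
All other entries are zero. Row $i$ depends only on ballot $i$. Its sum $X_i$ is the operator that erases that ballot:
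$$(X_i\varphi)(d)=\varphi(d^{-i}). \tag{2}$$

**Definition 3 (Surrogate score).** Let $C_{ih}$ be the cofactors of $E(a)$. The *surrogate score* of agent $i$ on ticket $t$, and the *remaining mass* after ticket $t$, are
$$R_i(t)=\big(C_{i,h(t)}\,\delta_t\big)(d^{-i}),\qquad Q_a(t)=\big(\det E(a)\;u_t\big)(d).$$

**Lemma 1.** *The score $R_i(t)$ does not depend on ballot $i$. For every $t\ge1$,*
$$\sum_i R_i(t)=Q_a(t-1)-Q_a(t).$$

Both quantities have a simple description. In a given profile, call an agent *active at time $t$* if she owns a valid ticket among the first $t$, where validity refers to the degrees of that profile. The directed cycles of a single-nomination profile are vertex-disjoint. For a cycle $K$, define
$$\kappa_K(t)=\begin{cases}1&\text{if some member of $K$ is not active at time $t$,}\\ 0&\text{if all members are active and $|K|$ is even,}\\ 2&\text{if all members are active and $|K|$ is odd.}\end{cases}$$

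**Lemma 2.**

*(i) We have $Q_a(t)=u_t(d)\prod_K\kappa_K(t)$, where $K$ ranges over the cycles of $a$.*

*(ii) Suppose that the following hold in the profile $a^{-i}$:*

- *ticket $t$ is valid;*
- *there is a path $h(t)=v_0\to v_1\to\dots\to v_m=i$ with $m\ge0$;*
- *the agents $v_1,\dots,v_m$ are active at time $t-1$.*

*Then*
$$R_i(t)=\frac{(-1)^m}{2}\,Q_{a^{-i}}(t-1).$$
*In every other case $R_i(t)=0$.*

In words, the owner of a ticket is paid as if she had abstained. Any overpayment is charged to her nominee. That charge is computed as if the nominee had abstained, so its own error passes to the next agent on the path. The factors $\kappa_K$ account for paths that close up.

Lemma 1 will show that the scores sum to one. The next lemma shows that no agent is charged more in total than she receives.

**Lemma 3.** *For every agent $i$ and every $t_0\ge0$,*
$$\sum_{t>t_0}R_i(t)\ \ge\ -\mathbf 1[i\text{ is active at time }t_0]\;Q_{a^{-i}}(t_0).$$
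*In particular, $\sum_{t\ge1}R_i(t)\ge0$.*

### 4.3 The mechanism and its guarantee

> **Mechanism 1 (Surrogate selection)**
>
> 1. For each agent $i$, erase her ballot and compute $R_i(t)$ for $t\le n^2+n$ by Lemma 2.
> 2. Set
> $$p_i=\sum_{t=1}^{n^2}R_i(t)+\frac1{1-2^{-n}}\sum_{t=n^2+1}^{n^2+n}R_i(t).$$
> 3. Select agent $i$ with probability $p_i$.

The expression in Step 2 equals $\sum_{t\ge1}R_i(t)$, with the geometric tail summed in closed form.

**Theorem 1.** *In the single-nomination model, the numbers $p_i$ form a probability distribution and can be computed exactly in polynomial time. Mechanism 1 is impartial. On every profile, its winner $W$ satisfies*
$$\Pr[d_W\le\Delta-k]\le2^{1-k}\qquad\text{for all integers }k\ge1 .$$
*Consequently $\mathbb E[d_W]\ge\Delta-2$.*

**Corollary 1.** *For every $n\ge4$, the optimal loss of an impartial mechanism in the single-nomination model lies between $1/2$ and $2$, with or without abstentions.*

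## 5 Selection with multiple nominations

Our proof of nonnegativity uses the fact that each ballot names one agent. For unrestricted ballots we keep the principle that the winner is determined from her peers' ballots alone, but we enforce it through a fixed point instead of a linear correction. This section applies equally to weighted ballots $a_{ij}\in[0,1]$.

### 5.1 Surrogate degrees

A *muting vector* $b\in[0,1]^n$ discounts ballot $i$ by the fraction $b_i$. It gives the surrogate degrees
$$z_j(b)=\sum_i(1-b_i)a_{ij}.$$
We want the winner to be fully muted, and we want the muting to be determined by the surrogate degrees themselves. This circular requirement has a unique solution when the muting responds slowly to the degrees.

**Lemma 4.** *Let $B:\mathbb R^n\to[0,1]^n$ and $W:\mathbb R^n\to[n]$ be maps, chosen independently of the profile, such that for all $z,z'$,*
$$\|B(z)-B(z')\|_1\le\tfrac12\|z-z'\|_\infty\qquad\text{and}\qquad B_{W(z)}(z)=1. \tag{3}$$
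*Then on every profile the equation $b=B(z(b))$ has a unique solution $b^*$, and $\|b^*\|_1\le2\|B(d)\|_1$. Selecting $W(z(b^*))$ is a deterministic impartial mechanism.*

### 5.2 Choosing whom to mute

We perturb the degrees and mute the leader in proportion to her lead. If the lead is too small to mute her fully, the decision passes to a further round with larger noise.

Let $L=\lceil\log_2n\rceil$. For $r=1,\dots,L$, put
$$w_r=8\cdot2^r,\qquad\lambda_r=2^{17}\,4^r .$$
We have not optimized these constants. Let $\gamma_{r,j}$ be independent exponential variables with mean one, and write $\operatorname{clip}(x)=\min\{1,\max\{0,x\}\}$. Define the perturbed degrees, margins and leads by
$$Y_{r,j}(z)=z_j+\lambda_r\gamma_{r,j},\qquad m_{r,j}(z)=Y_{r,j}(z)-\max_{l\ne j}Y_{r,l}(z),\qquad m_r(z)=\max_j m_{r,j}(z).$$

Each round has a gate, which closes when the preceding round has a large lead:
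$$g_1=1,\qquad g_r(z)=\operatorname{clip}\big(2-m_{r-1}(z)/w_r\big)\quad(r\ge2).$$
Round $r$ proposes the muting vector $\beta_r(z)$ with entries
$$\beta_{r,j}(z)=\min\big\{g_r(z),\ \operatorname{clip}(m_{r,j}(z)/w_r)\big\}.$$

Let $B(z)$ be the coordinatewise maximum of $e_1,\beta_1(z),\dots,\beta_L(z)$. Let $W(z)$ be the leader of the first round $r$ with $m_r(z)\ge w_r$. If there is no such round, let $W(z)=1$.

**Lemma 5.** *For every value of the noise, $B$ and $W$ satisfy (3).*

> **Mechanism 2 (Selection by surrogate degrees)**
>
> 1. Draw the noise $(\gamma_{r,j})$, which determines $B$ and $W$.
> 2. Find the solution $b^*$ of $b=B(z(b))$.
> 3. Select $W(z(b^*))$.

**Theorem 2.** *In the multiple-nomination model, Mechanism 2 is impartial for every value of the noise, and its loss is $O(\log n)$.*

By the lower bound of [5], every deterministic mechanism in this lottery loses $n-1$ nominations on some profile. Randomization thus reduces the loss from linear to at most logarithmic.

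## 6 A worked example

We run Mechanism 1 on the cycle $1\to2\to3\to1$.

For agent 1, the erased profile is $2\to3\to1$, with degrees $(1,0,1)$. At level 1 she receives $1/2$ for her own ticket and is charged $1/4$ for the ticket of agent 3. At level 0, the three tickets give her $1/8$, $1/16$ and $-1/32$. Each lower level repeats these three amounts, scaled by a further $1/8$. Hence
$$p_1=\frac14+\frac87\cdot\frac5{32}=\frac{12}{28}.$$

The other two agents are handled in the same way.

| Agent | Score on own tickets | Correction | $p_i$ |
|---|---|---|---|
| 1 | $18/28$ | $-6/28$ | $12/28$ |
| 2 | $9/28$ | $-3/28$ | $6/28$ |
| 3 | $8/28$ | $+2/28$ | $10/28$ |
| Total | $5/4$ | $-1/4$ | $1$ |

The uncorrected shares allocate $5/4$ of the prize. The three corrections are computed from three different erased profiles, and together they remove exactly the excess. The asymmetry comes from the order of owners within a level. Drawing that order uniformly at random makes the mechanism symmetric and preserves impartiality and the loss bound.

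## 7 Concluding remarks

With one nomination per agent, impartiality costs a constant number of nominations, and the bias correction behind surrogate scoring rules attains this with an explicit formula. With unrestricted ballots, the cost is at most logarithmic.

Three questions remain. The exact constant in $[1/2,2]$ for single nominations is unknown. For multiple nominations, we do not know whether the logarithm is necessary. Finally, our results do not improve the deterministic $O(\sqrt n)$ bound of [5] for single nominations.

# Appendix

## A Missing proofs

### A.1 Proof of Proposition 1

Take the profile with $1\to2$, $2\to1$, $3\to1$, $4\to2$, and $j\to j-1$ for $j\ge5$. Agents 1 and 2 have degree two, agent 3 has degree zero, and all others have degree at most one.

One of agents 1 and 2 wins with probability at most $1/2$. Let her nominate agent 3 instead. Her winning probability is unchanged. She is now the only agent of degree two, and every other degree is at most one. The expected degree of the winner is therefore at most $3/2$. ∎

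### A.2 Proof of Lemma 1

The cofactor $C_{ih}$ involves only the rows of $E(a)$ other than row $i$, and $d^{-i}$ involves only the ballots other than ballot $i$. This proves the first claim.

For the second, let $h=h(t)$. By (2) and then (1),
$$\sum_iR_i(t)=\sum_i\big(X_iC_{ih}\,\delta_t\big)(d)=\big(\det E(a)\,\delta_t\big)(d)=Q_a(t-1)-Q_a(t).\qquad∎$$

### A.3 Proof of Lemma 2

**The action of the shifts.** The function $u_t$ is a product of factors $2^{-c_j(t,z)}$, and the $j$-th factor depends only on $z_j$. Lowering $z_j$ by one invalidates the earliest valid ticket of $j$. It therefore replaces $c_j$ by $\max\{c_j-1,0\}$.

Hence $1-S_j$ multiplies the $j$-th factor by $-1$ if $c_j\ge1$, and by $0$ otherwise. For any set $J$ of agents,
$$\Big(\prod_{j\in J}(1-S_j)\,u_t\Big)(z)=(-1)^{|J|}\,\mathbf 1[c_j(t,z)\ge1\text{ for all }j\in J]\;u_t(z). \tag{4}$$

**Part (i).** A permutation contributes to $\det E(a)$ only if each of its nontrivial cycles is a cycle of $a$. A cycle $K$ contributes
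$$(-1)^{|K|-1}\prod_{j\in K}(S_j-1)=-\prod_{j\in K}(1-S_j).$$
The cycles of $a$ are disjoint, so
$$\det E(a)=\prod_K\Big(1-\prod_{j\in K}(1-S_j)\Big). \tag{5}$$
Expand the product and apply (4). The factor for $K$ becomes
$$1-(-1)^{|K|}\,\mathbf 1[\text{all of $K$ is active at time }t],$$
which is $\kappa_K(t)$.

**Part (ii).** Let $h=h(t)$. A permutation contributing to $C_{ih}$ sends $i$ to $h$, and sends every other agent either to herself or to her nominee. Its cycle through $i$ must therefore follow a path $h=v_0\to\dots\to v_m=i$ in $a^{-i}$. If no such path exists, then $C_{ih}=0$.

If the path exists, it is unique. It also avoids every cycle of $a^{-i}$, because a walk that meets a cycle never leaves it, and $i$ has no outgoing edge in $a^{-i}$. The permutation cycle through $i$ has sign $(-1)^m$, so
$$C_{ih}=\prod_{s=1}^m(1-S_{v_s})\cdot\det E(a^{-i}).$$

By (5), this operator is a signed sum of products $\prod_{j\in J}(1-S_j)$ over sets $J$ that do not contain $h$. Also,
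$$\delta_t=\tfrac12\,\mathbf 1[\text{ticket $t$ is valid}]\;u_{t-1},$$
and the indicator depends only on $z_h$. The operator therefore leaves the indicator untouched. Applying (4) at $z=d^{-i}$, together with part (i), gives the stated formula. ∎

### A.4 Proof of Lemma 3

For any profile, Lemma 2 gives $0\le Q(t)\le2^nu_t$ and $Q(0)=1$. Every ticket of level at most zero is valid, so $Q(t)\to0$ geometrically. Since $|R_i(t)|\le Q_{a^{-i}}(t-1)/2$, all the series converge absolutely.

From now on we work in the profile $a^{-i}$ and write $Q=Q_{a^{-i}}$. Agent $i$ has the same valid tickets there as in $a$, and she lies on no cycle.

An invalid ticket leaves $Q$ unchanged. A valid ticket halves $u$, and it changes at most one cycle factor, from $1$ to either $0$ or $2$. Hence $Q$ is nonincreasing. If the ticket is valid and its owner lies on no cycle, then $Q(t)=Q(t-1)/2$.

Put $D(t)=\mathbf 1[i\text{ is active at time }t]\,Q(t)$. We claim that
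$$R_i(t)\ge D(t)-D(t-1)\qquad\text{for all }t\ge1. \tag{6}$$
There are three cases.

1. Ticket $t$ is the first valid ticket of $i$. Then $D(t-1)=0$ and $R_i(t)=Q(t-1)/2=Q(t)=D(t)$.
2. Ticket $t$ is any other ticket, and $R_i(t)\ge0$. The activity of $i$ does not change at time $t$, so $D(t)-D(t-1)\le0$.
3. We have $R_i(t)<0$. By Lemma 2, the ticket is valid, agent $i$ is active at time $t-1$, and the owner has a path to $i$. The owner thus lies on no cycle, and $R_i(t)=-Q(t-1)/2=D(t)-D(t-1)$.

Summing (6) over $t>t_0$ and using $D(t)\to0$ proves the inequality. Nobody is active at time $0$, which gives the last claim. ∎

### A.5 Proof of Theorem 1

**Feasibility and impartiality.** The first $n^2$ tickets are those of levels $n-1,\dots,0$. After them, in every profile, all agents are active and all tickets are valid. Lemma 2 then gives
$$R_i(t+n)=2^{-n}R_i(t)\qquad\text{for }t>n^2 .$$
Hence $p_i=\sum_{t\ge1}R_i(t)$. Step 2 adds $O(n^2)$ rational numbers with $O(n^2)$ bits each, so the computation takes polynomial time.

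Lemma 3 gives $p_i\ge0$. By Lemma 1, $p_i$ does not depend on ballot $i$, and
$$\sum_ip_i=Q_a(0)-\lim_{t\to\infty}Q_a(t)=1 .$$

**The tail bound.** Fix $k\ge1$. Let $t_0$ be the number of tickets with level greater than $\Delta-k$. The agents active at time $t_0$ in the profile $a$ are
$$U=\{j:d_j>\Delta-k\}.$$

If $i\notin U$, then $i$ is inactive up to time $t_0$, so Lemma 2 gives $R_i(t)=0$ for $t\le t_0$. By Lemmas 1 and 3,
$$\sum_{i\notin U}p_i=Q_a(t_0)-\sum_{i\in U}\sum_{t>t_0}R_i(t)\ \le\ Q_a(t_0)+\sum_{i\in U}Q_{a^{-i}}(t_0)=:\Sigma. \tag{7}$$

Let $s=|U|\ge1$. The number of tickets among the first $t_0$ that are valid in $a$ is
$$\Phi=\sum_{j\in U}(d_j-\Delta+k)\ \ge\ k+s-1 .$$
It suffices to prove that $\Sigma\le2^{s-\Phi}$, since this is at most $2^{1-k}$.

Let $c$ be the number of odd cycles of $a$ contained in $U$. Lemma 2(i) gives
$$Q_a(t_0)\le2^{c-\Phi}.$$
Erasing ballot $i$ doubles $u_{t_0}$ if $i$ nominates a member of $U$, and otherwise leaves it unchanged. It creates no cycle and activates no agent. Hence
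$$Q_{a^{-i}}(t_0)\le2^{c+1-\Phi}.$$
This bound improves to $2^{c-\Phi}$ if $i$ does not nominate a member of $U$. It also improves to $2^{c-\Phi}$ if $i$ lies on one of the $c$ odd cycles, because erasing her ballot destroys that cycle.

We now distinguish three cases.

- **$s=1$.** Here $c=0$, and the only member of $U$ cannot nominate herself. So $\Sigma\le2\cdot2^{-\Phi}$.

- **$s=2$.** Again $c=0$. If the two members nominate each other, they form an active even cycle. Then $Q_a(t_0)=0$ and $\Sigma\le(2+2)2^{-\Phi}$. Otherwise one of them does not nominate a member of $U$, and $\Sigma\le(1+1+2)2^{-\Phi}$.

- **$s\ge3$.** At least $3c$ members of $U$ lie on the odd cycles. Write $s=3c+r$ with $r\ge0$. Then
$$\Sigma\le(1+3c+2r)\,2^{c-\Phi},$$
so we need $1+3c+2r\le4^c2^r$. If $c=0$, then $r\ge3$ and $1+2r\le2^r$. If $c\ge1$, then $4^c2^r\ge4^c(1+r)\ge1+3c+4r$.

This proves the tail bound. Finally,
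$$\Delta-\mathbb E[d_W]=\sum_{k\ge1}\Pr[d_W\le\Delta-k]\le\sum_{k\ge1}2^{1-k}=2.\qquad∎$$

Corollary 1 follows by combining Theorem 1 with Proposition 1.

### A.6 Proof of Lemma 4

The entries of $a$ lie in $[0,1]$, so
$$\|z(b)-z(b')\|_\infty\le\|b-b'\|_1 .$$
Thus $b\mapsto B(z(b))$ is a $\frac12$-contraction of $[0,1]^n$ in the $\ell_1$ norm, and it has a unique fixed point $b^*$. Since $z(0)=d$,
$$\|b^*\|_1\le\|B(z(b^*))-B(z(0))\|_1+\|B(d)\|_1\le\tfrac12\|b^*\|_1+\|B(d)\|_1 .$$
This gives the norm bound.

Suppose that $i$ wins. Then $b_i^*=1$ by (3), so $z(b^*)$ is unchanged when ballot $i$ is replaced by any other ballot. The same $b^*$ is therefore the unique fixed point for the new profile, and $i$ wins again. Given the other ballots, agent $i$ thus wins either with all of her possible ballots or with none. ∎

### A.7 Proof of Lemma 5

The functions $m_{r,j}$ and $m_r$ are $2$-Lipschitz in the $\ell_\infty$ norm. Hence each $\beta_{r,j}$ is $(2/w_r)$-Lipschitz.

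At most one agent has a positive margin in a given round, so $\beta_r(z)$ has at most one nonzero entry. The vectors $\beta_r(z)$ and $\beta_r(z')$ therefore differ in at most two coordinates, and
$$\|B(z)-B(z')\|_1\le\sum_r\|\beta_r(z)-\beta_r(z')\|_1\le\sum_{r\ge1}\frac4{w_r}\|z-z'\|_\infty=\tfrac12\|z-z'\|_\infty .$$

Suppose that round $r$ selects agent $j$. Then $m_{r,j}(z)\ge w_r$. Either $r=1$ or $m_{r-1}(z)<w_{r-1}<w_r$, and in both cases $g_r(z)=1$. Thus $B_j(z)=1$. If no round selects, then $W(z)=1$, and $B_1(z)=1$ by construction. ∎

### A.8 Proof of Theorem 2

Impartiality follows from Lemmas 4 and 5. Fix a profile, and write $z^*=z(b^*)$ and $M=\|b^*\|_1$. Then
$$d_j-M\le z_j^*\le d_j\qquad\text{for all }j. \tag{8}$$

**Step 1: small leads are rare.** Let $\gamma$ be exponential with mean one. For every real $s$ and every $x>0$,
$$\Pr[\gamma\ge s+x]\ge e^{-x}\Pr[\gamma\ge s].$$
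Conditioning on the noise of all agents other than $j$, we obtain
$$\Pr[m_{r,j}(d)\ge x]\ge e^{-x/\lambda_r}\Pr[m_{r,j}(d)\ge0].$$
The events on the left are disjoint for different $j$, and the events on the right cover the sample space. Summing over $j$ gives $\Pr[m_r(d)<x]\le x/\lambda_r$.

Let $I_r=\mathbf 1[m_r(d)<4w_r]$ and $N=\sum_{r=1}^LI_r$. The $I_r$ are independent, and
$$\Pr[I_r=1]\le4w_r/\lambda_r=2^{-12-r}.$$
Therefore
$$\mathbb E[N]\le2^{-12},\qquad\mathbb E\big[2^{12N}\big]\le\prod_{r\ge1}(1+2^{-r})\le e. \tag{9}$$

**Step 2: little is muted.** If $I_r=0$ and $r<L$, then $m_r(d)\ge2w_{r+1}$, so $g_{r+1}(d)=0$. Hence at most $N+1$ of the vectors $\beta_r(d)$ are nonzero, and $\|B(d)\|_1\le N+2$. Lemma 4 gives
$$M\le2N+4,$$
and so $\mathbb E[M]\le5$.

**Step 3: an early round decides.** Let $\rho$ be the round that selects the winner at $z^*$, with $\rho=L+1$ if agent 1 wins by default. We claim that $\rho\le2N+1$. This is immediate if $2N+1>L$.

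Otherwise, some $r\in\{N+1,\dots,2N+1\}$ has $I_r=0$. For this $r$, inequality (8) gives
$$m_r(z^*)\ge m_r(d)-M\ge4w_r-(2N+4)\ge w_r,$$
because $3w_r\ge48\cdot2^N$. Thus $\rho\le r$, which proves the claim.

By (9) and Markov's inequality,
$$\Pr[\rho\ge r]\le\Pr\big[N\ge(r-1)/2\big]\le e\cdot64^{-(r-1)}. \tag{10}$$

**Step 4: the loss.** Let $\Gamma_r=\max_j\gamma_{r,j}$. It has mean $\sum_{j\le n}1/j$ and variance $\sum_{j\le n}1/j^2$, so
$$\mathbb E[\Gamma_r^2]\le(\ln n+2)^2 .$$

If $\rho\le L$, the winner $W$ maximizes $z_j^*+\lambda_\rho\gamma_{\rho,j}$ over $j$. Comparing her with an agent of degree $\Delta$ and using (8), we get
$$\Delta-d_W\le M+\lambda_\rho\Gamma_\rho .$$
If $\rho=L+1$, the gap is at most $n$. By the Cauchy–Schwarz inequality and (10),
$$\begin{aligned}\mathbb E[\Delta-d_W]&\le\mathbb E[M]+\sum_{r=1}^L\lambda_r\sqrt{\Pr[\rho=r]\;\mathbb E[\Gamma_r^2]}+n\Pr[\rho=L+1]\\&\le5+2^{17}\sqrt e\,(\ln n+2)\sum_{r\ge1}4^r\,8^{-(r-1)}+e\,n\,64^{-L}.\end{aligned}$$
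The series equals $8$, and the last term is at most one because $2^L\ge n\ge2$. The loss is therefore $O(\log n)$. ∎
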